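# Existence of PI-exponents of Lie algebras over arbitrary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Lie algebra with exponentially bounded codimensions has a PI-exponent. The ground field is arbitrary, and no finiteness conditions are imposed on the algebra. The same holds for Leibniz and Poisson algebras, for Jordan algebras in characteristic different from two, and for alternative algebras in characteristic different from three.

## 1. Introduction

Recall that the $n$-th *codimension* $c_n(A)$ of an algebra $A$ over a field $\Bbbk$ is the dimension of the space of multilinear polynomials in $n$ variables modulo the identities of $A$. If $c_n(A)\le C^n$ for some constant $C$, one may ask whether the limit
$$\exp(A)=\lim_{n\to\infty}\sqrt[n]{c_n(A)},$$
called the *PI-exponent* of $A$, exists. For associative PI-algebras, the exponential bound is due to Regev [12]. In characteristic zero, the existence and integrality of their exponents were conjectured by Amitsur and proved by Giambruno and Zaicev [3, 4].

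For Lie algebras, where a nontrivial identity does not guarantee an exponential bound (see the survey [8]), existence was established for particular classes. In characteristic zero, this was done by Mishchenko and Petrogradsky [9] for algebras with nilpotent commutator subalgebra, and by Zaicev [17] for finite-dimensional algebras. Petrogradsky [10] extended the former result to all fields. Zaicev and Mishchenko [19] found a solvable Lie algebra whose upper and lower exponents are not integers, and the two were later shown to coincide [16]. Finite-dimensional Jordan and alternative algebras of characteristic zero were treated by Giambruno, Shestakov and Zaicev [2].

On the other hand, Zaicev [18] constructed nonassociative algebras with exponentially bounded codimensions and no PI-exponent. Repovš and Zaicev [13] gave unital examples, and asked for classes of algebras in which the exponent always exists. We show that Lie algebras form such a class in every characteristic.

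**Theorem** (Th. 6.3). *Let $A$ be a Lie algebra over an arbitrary field. If the codimensions of $A$ are exponentially bounded, then $\exp(A)$ exists. The same is true for Leibniz, Poisson and associative algebras over any field, for Jordan algebras if $\operatorname{char}\Bbbk\ne2$, and for alternative algebras if $\operatorname{char}\Bbbk\ne3$.*

The proof uses no structure theory. We show that the codimensions are almost submultiplicative: for some $\gamma>0$,
$$c_N(A)\le c_M(A)^{N/M}\,e^{2N/(\log N)^\gamma}$$
whenever $N$ is large and $N^{4/5}\le M\le N^{9/10}$. In positive characteristic the $S_N$-modules involved are not semisimple, so their dimensions cannot be read off from Young diagrams. We work with permutations instead, and rewrite them so that they almost preserve a partition of the variables into small sets.

Two ingredients of the rewriting are classical. The elimination of decreasing subsequences comes from Latyshev's proof [6] of Regev's theorem. The sparsity of a pattern-avoiding permutation matrix cut into blocks is familiar from the work of Marcus and Tardos [7]. We alternate these two steps many times, merging blocks as we go.

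Section 2 fixes the notation and collects two facts about symmetric groups. In Section 3, we isolate a property shared by all the algebras in the theorem and deduce a normal form. In Section 4, we find elements of the group algebra that annihilate all multilinear polynomials, and in Section 5 we use them to rewrite permutations. The inequality and the theorem are proved in Section 6.

## 2. Recollections

An *algebra* is a vector space over $\Bbbk$ with finitely many bilinear operations. A *multiplication operator* $T_a$ is left or right multiplication by $a$ with respect to one of them. In a product of such operators, different factors may be of different kinds.

We write $[n]=\{1,\ldots,n\}$. Let $P_n=P_n(A)$ be the space of multilinear polynomials in $x_1,\ldots,x_n$ modulo the identities of $A$. It is an $S_n$-module of dimension $c_n=c_n(A)$. Every monomial of degree $n+1\ge 2$ contains a product of two variables, so if $A$ has $\nu$ operations, then
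$$c_{n+1}\le \nu(n+1)^2c_n. \tag{1}$$

For $X\subset[n]$, the subgroup of permutations fixing all points outside $X$ is denoted by $S_X$. We regard $S_m^j$ as a subgroup of $S_n$ for $n\ge jm$. The general facts about modular representations used in the next two lemmas can be found in [15, Part III].

**Lemma 2.1.** *For all sufficiently large $m$, there is a nonzero idempotent $e_m\in\Bbbk S_m$ such that, for each $j\geq 1$, every $S_m^j$-module not annihilated by $e_m^{\otimes j}$ has dimension at least $m^{jm/3}$.*

*Proof.* Let $p$ be the characteristic of $\Bbbk$ if it is positive, and let $p=2$ otherwise. Consider the partition
$$\kappa=\bigl((p-1)u,\,(p-1)(u-1),\,\ldots,\,p-1\bigr),$$
where $u$ is maximal subject to $m':=|\kappa|\le m$. A box with arm length $a$ has hook length $a+\lfloor a/(p-1)\rfloor+1$, which is prime to $p$ and at most $pu$.

Thus the Specht module $S^\kappa$ is absolutely irreducible and projective, and
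$$\dim S^\kappa\ge m'!/(pu)^{m'}=m^{m/2-o(m)}.$$
Let $e_m\in\Bbbk S_{m'}\subset\Bbbk S_m$ be the central idempotent of its block. A module not annihilated by $e_m^{\otimes j}$ contains $(S^\kappa)^{\otimes j}$. ∎

We keep these particular idempotents throughout. For a vector space $U$, let $U_m^{(t)}$ be the quotient of $U^{\otimes t}$ by $\Bbbk S_t\,e_mU^{\otimes t}$. If $t<m$, we set $U_m^{(t)}=U^{\otimes t}$.

**Lemma 2.2.** *For each $m$ as above, there is $d$ with the following property. If $\dim U=b$ and $t\ge0$, then $U_m^{(t)}$ has a $GL(U)$-stable filtration whose quotients have dimension at most $2^{bd}\binom{t+bd}{bd}$.*

*Proof.* In characteristic zero, $U_m^{(t)}$ is a sum of Schur modules whose diagrams do not contain $\kappa$. These diagrams lie in the union of the first $m$ rows and the first $m$ columns. By the Pieri rules, each such module occurs in the degree $t$ component of $S(U\otimes\Bbbk^m)\otimes\Lambda(U\otimes\Bbbk^m)$. So we may take $d=m$.

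In characteristic $p>0$, choose $q=p^z-1\ge m$ and put $d=qm$. We first show that
$$a_d=\sum_{\sigma\in S_d}\operatorname{sgn}(\sigma)\sigma$$
belongs to the two-sided ideal generated by $e_m$. (Statements of this kind go back to Razmyslov, cf. [11].)

By James's criterion [5, Th. 24.4], $S^\lambda$ has a trivial submodule if $\lambda_i\equiv-1\pmod{p^{z_i}}$ for all $i$, where $z_i$ is minimal with $p^{z_i}>\lambda_{i+1}$. This applies to $(q^m)$. Hence the sign module is a composition factor of the Specht module of the conjugate diagram $(m^q)$, and that diagram contains $\kappa$.

Let $R\subset\Bbbk S_d$ be a left ideal that is a projective cover of the sign module. By Brauer reciprocity, the ordinary character of $R$ contains that of $(m^q)$, so $e_mR\ne0$ by the branching rule. The nonzero submodule $\Bbbk S_d\,e_mR$ contains the socle of $R$. That socle is a copy of the sign module in $\Bbbk S_d$, so it equals $\Bbbk a_d$.

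Now identify $U^{\otimes t}$ with the space of polynomials in the entries of a $b\times t$ matrix that are linear in each column. By the straightening law [1], it has a basis of bideterminants $(S|T)$. Here $S$ is semistandard with entries in $[b]$, the tableau $T$ is standard of the same shape, and columns correspond to minors. For fixed $T$, the span of these elements is $GL(U)$-stable modulo bideterminants whose sequence of column lengths is lexicographically larger.

A bideterminant with a column of length at least $d$ lies in $\Bbbk S_t\,a_dU^{\otimes t}$, so it vanishes in $U^{(t)}_m$. A semistandard tableau with fewer than $d$ rows is determined by the multiplicities of the entries in each row. There are therefore at most $\binom{t+bd}{bd}$ such tableaux. ∎

## 3. Algebras with enough derivations

### 3.1. Definition and examples

**Definition 3.1.** An algebra $A$ *has enough derivations* if there are integers $k\ge s\ge1$ and a multilinear polynomial $D(y_1,\ldots,y_s;x)$, written as an operator $D(y_1,\ldots,y_s)$ applied to $x$, with the following properties.

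1. For all $a_1,\ldots,a_s\in A$, the operator $D(a_1,\ldots,a_s)$ is a derivation of $A$.
2. Modulo the identities of $A$ and monomials containing a product of two of the variables $y_i$, each expression $T_{y_1}\cdots T_{y_k}x$ is a linear combination of multilinear expressions
$$T_{y_{i_1}}\cdots T_{y_{i_{k-s}}}D(y_{i_{k-s+1}},\ldots,y_{i_k})x .$$

For Lie algebras, one takes $k=s=1$ and $D(y)=\operatorname{ad}y$. A reader interested only in that case may skip the next proposition.

**Proposition 3.2.** *Leibniz, Poisson and associative algebras have enough derivations. So do Jordan algebras if $\operatorname{char}\Bbbk\ne2$, and alternative algebras if $\operatorname{char}\Bbbk\ne3$.*

*Proof.* We write $\equiv$ for the congruence in Definition 3.1, and $L_a,R_a$ for left and right multiplications. Since $[D,T_a]=T_{D(a)}$, we have $DT_a\equiv T_aD$. The position of the factor $D$ in a product is therefore irrelevant.

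For right Leibniz algebras, take $k=2$ and $D(a)=R_a$, and use $L_aL_b=-L_aR_b$. The left case is symmetric.

For Poisson algebras, take $k=2$ and $D(a)=\{a,-\}$, and use $L_aL_b\equiv0$ for the commutative product.

For associative algebras, take $k=2$ and $D(a)=L_a-R_a$. Then $L_aL_b\equiv R_aR_b\equiv0$ and $R_bL_a=L_aR_b\equiv-L_aD(b)$.

In the remaining cases we use the standard inner derivations [14]. For Jordan algebras, take $k=3$ and $D(a,b)=[R_a,R_b]$. The linearized Jordan identity gives $R_aR_bR_c\equiv-R_cR_bR_a$, whence
$$2R_aR_bR_c\equiv R_aD(b,c)-R_bD(c,a)+R_cD(a,b).$$

For alternative algebras, take $k=3$ and $D(a,b)x=[[a,b],x]-3(a,b,x)$. The associator is alternating, so each of $L_aL_b$, $R_aR_b$ and $[L_a,R_b]$ is congruent to a multiple of $D(a,b)$. In a product of three multiplications, two are on the same side, and at most one transposition makes them adjacent. ∎

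From now on, $A$ has enough derivations and satisfies $c_n\le C^n$ for all $n$, where $C\ge2$. All constants, including those implicit in $O(\cdot)$, depend only on $A$.

### 3.2. A normal form

For $r\ge1$, let $W_{r,t}$ be the quotient of $P_{r+t}$, taken in the variables $z_1,\ldots,z_r,y_1,\ldots,y_t$, by the span of the monomials containing a product of two of the $y_i$.

**Proposition 3.3.** *The space $W_{r,t}$ is spanned by the multilinear expressions*
$$F(\delta_1z_1,\ldots,\delta_rz_r,y_{i_1},\ldots,y_{i_q}),\qquad q\le2kr, \tag{2}$$
*where $F$ is a monomial and each $\delta_i$ is a possibly empty product of derivations $D(y_{j_1},\ldots,y_{j_s})$. The class of (2) does not depend on the order of the factors in each $\delta_i$.*

*Proof.* Any monomial has the form (2) if the bound on $q$ is ignored. Suppose that $q>2kr$ and that $F$ contains no product of two $y$'s.

Then $F$ is obtained from a binary tree with $r$ leaves by placing operators $T_y$ on its $2r-1$ edges, the root edge included. Some edge carries $k$ consecutive operators. We rewrite their product by Definition 3.1, and distribute the resulting derivation by the Leibniz rule over the arguments to which it is applied. The terms in which it acts on some $y_i$ vanish in $W_{r,t}$. In the other terms it is absorbed by some $\delta_i$, and $q$ decreases. This proves the first assertion.

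For two of our derivations $D'$ and $D(y_{j_1},\ldots,y_{j_s})$, we have
$$[D',D(y_{j_1},\ldots,y_{j_s})]=\sum_aD(y_{j_1},\ldots,D'y_{j_a},\ldots,y_{j_s}).$$
Every monomial of $D'y_{j_a}$ contains a product of two $y$'s, which proves the second assertion. ∎

## 4. Annihilators of multilinear polynomials

We shall show that permuting a small proportion of the variables produces only small simple modules.

**Proposition 4.1.** *There is a constant $K\ge1$ such that, for $1\le b\le N$, every composition factor of the restriction of $P_N$ to $S_b$ has dimension at most $(KN/b)^{Kb}$.*

*Proof.* Call the first $b$ variables $z_1,\ldots,z_b$. Let $P^{(t)}\subset P_N$ be spanned by the multilinear polynomials in the $z_i$ and in at most $t$ monomials formed from the other variables. This is an exhaustive $S_b$-stable filtration, and $P^{(t)}/P^{(t-1)}$ is a sum of quotients of $W_{b,t}$. So it suffices to treat $W_{b,t}$ with $t\le N$.

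Choose $q\le2kb$ of the variables $y_i$, and split the remaining ones into ordered $s$-tuples. These tuples define derivations $D_1,\ldots,D_v$, where $v\le N$. Let $W\subset W_{b,t}$ be the span of the expressions (2) with those $q$ variables as their last arguments and those derivations as their factors.

By Proposition 3.3, the space $W_{b,t}$ is a sum of such $S_b$-submodules, so it suffices to treat $W$. The group $S_v$ acts on $W$ by permuting the tuples, and this action commutes with that of $S_b$.

For $n\le v$, let $E_n\subset P_{b+q+sn}$ be the span of the analogous expressions whose factors are just $D_1,\ldots,D_n$. Let $U$ be the permutation module of $S_b$, with basis $u_1,\ldots,u_b$. Define
$$\Phi_n\colon E_n\otimes U^{\otimes(v-n)}\longrightarrow W$$
by sending $f\otimes u_{i_{n+1}}\otimes\cdots\otimes u_{i_v}$ to the result of the substitution
$$z_i\mapsto\Bigl(\prod_{a:\ i_a=i}D_a\Bigr)z_i$$
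in $f$. The order of the derivations is immaterial in $W$. Hence $\Phi_n$ is surjective and equivariant for $S_b\times S_n\times S_{v-n}$, where $S_b$ acts diagonally on the source.

Fix $m$ such that $e_m$ is defined and $m^{1/3}\ge C^{2k+1+s}$. Put
$$W_j=\Bbbk S_v\,e_m^{\otimes j}W\quad\text{if } jm\le v,\qquad W_j=0\quad\text{otherwise}.$$
This is a decreasing filtration of $W=W_0$. If $b<jm\le v$, then
$$\dim E_{jm}\le C^{(2k+1)b+sjm}<m^{jm/3}.$$
By Lemma 2.1, the element $e_m^{\otimes j}$ then annihilates $E_{jm}$, and hence $W$. So $W_j=0$ whenever $jm>b$.

Suppose that $jm\le\min(b,v)$. The map $e_m^{\otimes j}\Phi_{jm}$ induces a map of $S_b$-modules
$$E_{jm}\otimes U_m^{(v-jm)}\longrightarrow W_j/W_{j+1},$$
and the $S_v$-translates of its image span the target. By Lemma 2.2, each composition factor of the source has dimension at most
$$C^{(2k+1+s)b}\,2^{bd}\binom{N+bd}{bd}\le C^{(2k+1+s)b}(4eN/b)^{bd}.$$
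Since $m$ and $d$ are constants, the result follows. ∎

**Corollary 4.2.** *There are constants $0<\alpha<1$ and $m_0$ such that $e_m^{\otimes j}P_N=0$ whenever $m\ge m_0$ and $Nm^{-\alpha}\le jm\le N$.*

*Proof.* Put $b=jm$. An idempotent acting nontrivially on a module acts nontrivially on some composition factor. So if $e_m^{\otimes j}P_N\ne0$, then Lemma 2.1 and Proposition 4.1 give $m^{b/3}\le(KN/b)^{Kb}$. This means that $b\le KNm^{-1/(3K)}$. It remains to take $\alpha=1/(4K)$ and $m_0$ large enough. ∎

## 5. Rewriting permutations

Let $J\subset\Bbbk S_N$ be the annihilator of $P_N$. It is a two-sided ideal.

Fix a total order on $[N]$, not necessarily the usual one. We call a permutation $\tau$ *straight on* $Y\subset[N]$ if, for each $m\ge m_0$, one can remove fewer than $Nm^{-\alpha}$ points of $Y$ and split the rest into at most $m$ subsets on each of which $\tau$ is increasing.

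**Lemma 5.1.** *Modulo $J$, every permutation $\tau$ is a linear combination of permutations that agree with $\tau$ outside $Y$ and are straight on $Y$.*

*Proof.* Suppose that the condition fails for some $m$. Choose a maximal family $Y_1,\ldots,Y_j$ of disjoint $m$-element subsets of $Y$ on which $\tau$ is decreasing. On the rest of $Y$ there is no decreasing subsequence of length $m$. By Dilworth's theorem, the rest is a union of fewer than $m$ increasing subsequences. Therefore $jm\ge Nm^{-\alpha}$.

By Corollary 4.2 and conjugation, $J$ contains a nonzero element of $\Bbbk[S_{Y_1}\times\cdots\times S_{Y_j}]$. After multiplication by a group element and a scalar, its coefficient at the identity is $1$.

Thus $\tau$ is congruent to a combination of permutations $\tau\pi$ with $1\ne\pi\in\prod S_{Y_i}$. All of them are lexicographically smaller than $\tau$, since $\tau$ decreases on each $Y_i$. We conclude by induction. ∎

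**Proposition 5.2.** *Put $\gamma=\alpha/4$, and let $N$ be sufficiently large. Suppose that a set $X\subset[N]$ is partitioned into blocks of size at most $\sqrt N$. Then, modulo $J$, the algebra $\Bbbk S_X$ is spanned by at most $e^{N/(\log N)^\gamma}$ cosets*
$$\rho\,(S_{G_1}\times\cdots\times S_{G_h}).$$
*For each of these cosets, $X=G_1\sqcup\cdots\sqcup G_h$, and every $G_i$ is a union of blocks with $|G_i|\le N^{3/4}$.*

*Proof.* Set
$$m=\lfloor(\log N)^{1/3}\rfloor,\qquad\varepsilon=m^{-\alpha},\qquad\Delta=128m/\varepsilon.$$
We consider partitions of $X$ into $h$ unions of blocks, called *cells*, each of size at most $w$. Empty cells are allowed. We require that $h$ be a power of two and that $hw\le8N$. Packing the blocks greedily and adding empty cells, we obtain an initial partition with $w=2\sqrt N$ and $\sqrt N\le h\le4\sqrt N$.

Given such a partition and $\tau\in S_X$, call $i\in X$ *unsettled* if $i$ and $\tau(i)$ lie in different cells.

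*One round of merging.* Suppose that the set $Y$ of unsettled points has more than $2\varepsilon N$ elements. Order $[N]$ so that the cells are intervals, and apply Lemma 5.1 to $Y$. Let $\tau'$ be one of the resulting permutations.

There is a subset $Y'\subset Y$ with $|Y'|\ge|Y|/2$ that is a union of at most $m$ sets on which $\tau'$ increases. Along each of these sets, the pair
$$(\text{cell of }i,\ \text{cell of }\tau'(i))$$
is nondecreasing in both coordinates, so it takes fewer than $2h$ values. Join two distinct cells by an edge if they form such a pair for some $i\in Y'$. The resulting graph has at most $2mh$ edges.

At most $4mh/\Delta$ vertices have degree greater than $\Delta$. The number of points $i$ for which $i$ or $\tau'(i)$ lies in one of those cells is at most
$$2w\cdot\frac{4mh}{\Delta}\le\frac{\varepsilon N}{2}\le\frac{|Y|}{4}.$$
Discard these vertices and points. At least $|Y|/4$ points of $Y'$ remain. Each of them is either already settled for $\tau'$ or corresponds to an edge of the remaining graph.

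The edges of that graph split into at most $2\Delta$ matchings. So one matching, together with the points already settled, accounts for at least $|Y|/(8\Delta)$ points. Extend this matching to a pairing of all the cells, and merge each pair.

The points outside $Y$ stay settled. Thus $\tau'$ has at most $(1-\frac1{8\Delta})|Y|$ unsettled points for the new partition. The number $h$ is halved, and $w$ is doubled.

*Iteration.* We repeat this procedure for each resulting permutation, with its own partition. At most $2\varepsilon N$ unsettled points remain after
$$O(\Delta\log(1/\varepsilon))=O(m^2\log m)=o(\log N)$$
rounds. In particular, we never run out of cells to merge, and the final cells have size at most $N^{1/2+o(1)}\le N^{3/4}$.

We then apply Lemma 5.1 once more to the set of unsettled points, now with the usual order. This shows that $\Bbbk S_X$ is spanned modulo $J$ by permutations $\tau$, each equipped with cells $G_1,\ldots,G_h$ and a set $Y$, such that:

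- $|Y|\le2\varepsilon N$;
- $\tau$ is straight on $Y$;
- all points outside $Y$ are settled.

*Counting the cosets.* The final partition is a coarsening of the initial one, so there are $e^{O(\sqrt N\log N)}$ possibilities for it. The coset $\tau\prod S_{G_a}$ is determined by the sets
$$\tau(G_a)=(G_a\setminus\tau(Y))\cup\tau(G_a\cap Y),$$
and hence by the partition and the restriction $\tau|_Y$.

Put $m_i=2^im$ and $n_i=2\varepsilon N2^{-\alpha i}$. Apply straightness with $m_0,m_1,\ldots$ of this sequence, and assign each point of $Y$ to the first $i$ for which it is not removed. We obtain $Y=\bigsqcup_{i\ge0}Y_i$, where $|Y_i|\le n_i$ and $Y_i$ splits into at most $m_i$ sets on which $\tau$ increases.

An increasing map is determined by its domain and image. So $\tau|_{Y_i}$ is determined by two subsets of $[N]$ of size at most $n_i$, each coloured with $m_i$ colours. This leaves at most $(eNm_i/n_i)^{2n_i}$ possibilities. The logarithm of the number of possible restrictions $\tau|_Y$ is therefore at most
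$$2\sum_{i\ge0}n_i\log\frac{eNm_i}{n_i}=O(\varepsilon N\log m)=o\!\left(\frac N{(\log N)^{\gamma}}\right).$$
This completes the proof. ∎

## 6. Almost submultiplicativity of codimensions

By (1), if one codimension vanishes, then so do all later ones, and $\exp(A)=0$. We therefore assume that $c_n\ge1$ for all $n$.

### 6.1. Cutting polynomials into pieces

Let $N$ be large, and put
$$\ell=\lfloor N^{1/4}\rfloor,\qquad u=\lceil(2k+1)N/\ell\rceil=O(N^{3/4}).$$
Call a multilinear monomial *light* if its degree is less than $\ell$, and a *core* if its degree lies in $[\ell,2\ell)$. A *configuration of type $(r,t)$* is a set of $r$ cores and $t$ light monomials whose sets of variables partition $\{x_1,\ldots,x_N\}$. Note that $r\le N/\ell$.

We order the types by declaring $(r',t')\prec(r,t)$ if $r'>r$, or if $r'=r$ and $t'<t$. Let $V_{r,t}\subset P_N$ be the span of all multilinear polynomials in the members of configurations of type $\preceq(r,t)$. These submodules form a filtration of $P_N=V_{0,N}$ with at most $(N+1)^2$ layers. Fix one layer $Q$, of type $(r,t)$.

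The product of two light monomials is either light or a core. So any expression in which two light members of a configuration of type $(r,t)$ are multiplied together vanishes in $Q$. In particular, $Q=0$ if $r=0$.

For $r\ge1$, Proposition 3.3 shows that $Q$ is spanned by the expressions
$$F(\delta_1h_1,\ldots,\delta_rh_r,g_1,\ldots,g_q),\qquad r+q\le u, \tag{3}$$
built from configurations of type $(r,t)$. Here the $h_i$ are cores, the $g_i$ are light, and each $\delta_i$ is a product of derivations $D$ with light arguments. The factors of each $\delta_i$ may be reordered without changing the class in $Q$.

Call an argument of $F$ in (3) *long* if its degree exceeds $\ell^2$, and *short* otherwise. The *pieces* of (3) are its short arguments and the individual factors $D$ of its long arguments. The set of indices of the variables of a piece is its *block*.

Every block has at most $\ell^2\le\sqrt N$ elements. Let $X$ be the union of the blocks. The other variables belong to the cores of long arguments, and there are at most $N/\ell^2$ such arguments. Hence
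$$N-|X|\le2N/\ell. \tag{4}$$

The *frame* of the expression (3) consists of the following data:

- the monomial $F$;
- for each long argument, its core and the set of blocks of its factors;
- for each short argument, its block and the numbers of cores and of light monomials from which it is built.

Once the frame is fixed, the pieces on different blocks can be chosen independently.

Let us count the frames up to the action of $S_N$. The monomial $F$, the cores of long arguments and the data for short arguments account for $e^{O(u\log N)}$ possibilities. It remains to choose the sizes of the blocks in the long arguments. These form at most $u$ integer partitions of total size at most $N$. For every $\theta>0$, the number of such choices is at most
$$e^{\theta N}\prod_{i\ge1}(1-e^{-\theta i})^{-u}\le e^{\theta N+2u/\theta}.$$
Taking $\theta=N^{-1/8}$, we find that there are $e^{O(N^{7/8})}$ orbits of frames.

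**Lemma 6.1.** *Let $Z\subset Q$ be the span of the expressions (3) with a given frame. Let $X=I_1\sqcup\cdots\sqcup I_h$, where each $I_a$ is a nonempty union of blocks. Then there are integers $0\le u_a\le u$ such that*
$$\dim\Bbbk[S_{I_1}\times\cdots\times S_{I_h}]Z\le\prod_{a=1}^hc_{|I_a|+u_a}.$$

*Proof.* Let $Z_a$ be the vector space whose basis consists of the pairs formed by a choice of pieces for the blocks in $I_a$ and a permutation $\sigma_a\in S_{I_a}$. Assembling the pieces and applying $\sigma_1\cdots\sigma_h$ defines a linear map
$$\mu\colon Z_1\otimes\cdots\otimes Z_h\to Q.$$
Its image is the space whose dimension we wish to bound.

We define a linear map $\pi_a\colon Z_a\to P_{|I_a|+u_a}$ by filling the arguments of $F$ as follows, and then applying $\sigma_a$.

- A short argument whose block lies in $I_a$ is filled with the chosen piece.
- Any other short argument is replaced by a new variable.
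- A long argument is replaced by a new variable, to which we apply, in a fixed order, those of its factors whose blocks lie in $I_a$.

The number $u_a$ of new variables depends only on the frame and on $I_a$, and it is at most $u$.

Fix basis vectors in all the spaces $Z_{a'}$ with $a'\ne a$. In each long argument, we may apply last the factors whose blocks lie in $I_a$. The resulting map $Z_a\to Q$ is therefore obtained from $\pi_a$ by substituting fixed polynomials for the new variables. So it vanishes on $\ker\pi_a$.

This holds for every $a$. Hence $\mu$ factors through $\bigotimes_a\pi_a(Z_a)$, and the bound follows. ∎

**Proposition 6.2.** *If $N$ is sufficiently large and $N^{4/5}\le M\le N^{9/10}$, then*
$$\frac{\log c_N}{N}\le\frac{\log c_M}{M}+\frac2{(\log N)^\gamma}.$$

*Proof.* Each layer $Q$ is the sum of $e^{O(N^{7/8})}$ submodules $\Bbbk S_NZ$, one for each orbit of frames. By (4), the index of $S_X$ in $S_N$ is at most $N^{2N/\ell}$. Therefore
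$$c_N\le e^{O(N^{7/8})}\max\dim\Bbbk S_XZ,$$
where the maximum is taken over all layers and frames.

The ideal $J$ annihilates $Q$. By Proposition 5.2, the space $\Bbbk S_XZ$ is a sum of at most $e^{N/(\log N)^\gamma}$ translates of spaces $\Bbbk[\prod S_{G_i}]Z$, where the $G_i$ are unions of blocks of size at most $N^{3/4}$.

For each such space, pack the $G_i$ greedily into sets $I_a$ of size between $M$ and $M+N^{3/4}$, possibly leaving one set of size less than $M$. There are at most $N/M\le N^{1/5}$ sets of the first kind. For each of them, (1) gives
$$c_{|I_a|+u_a}\le c_M\,e^{O(N^{3/4}\log N)}.$$
The leftover set contributes at most $C^{M+u}$. Since $\prod S_{G_i}\subset\prod S_{I_a}$, Lemma 6.1 yields
$$\dim\Bbbk\Bigl[\prod S_{G_i}\Bigr]Z\le c_M^{N/M}\,e^{O(N^{19/20}\log N)}.$$
Combining the estimates, we get
$$\log c_N\le\frac NM\log c_M+\frac N{(\log N)^\gamma}+O(N^{19/20}\log N),$$
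which implies the claim. ∎

### 6.2. The main theorem

It remains to iterate the last inequality, as in Fekete's lemma on subadditive sequences.

**Theorem 6.3.** *Let $A$ be an algebra over an arbitrary field that has enough derivations and exponentially bounded codimensions. Then $\exp(A)$ exists. In particular, this holds for Lie algebras, and for all algebras listed in Proposition 3.2, whenever their codimensions are exponentially bounded.*

*Proof.* Put $a_n=(\log c_n)/n$, so that $0\le a_n\le\log C$. Let $M$ be large, and let $N\ge M^{10/9}$.

Set $N_0=N$, and define $N_{i+1}=\lfloor N_i^{9/10}\rfloor$ as long as $N_i>M^{5/4}$. The last term $N_j$ lies between $M^{10/9}$ and $M^{5/4}$. So Proposition 6.2 applies to each pair $(N_i,N_{i+1})$ and to the pair $(N_j,M)$.

Since $\log N_{j-i}\ge(10/9)^i\log M$, we obtain
$$a_N\le a_M+\frac2{(\log M)^\gamma}\sum_{i\ge0}\Bigl(\frac9{10}\Bigr)^{\gamma i}=a_M+\frac{K'}{(\log M)^\gamma}$$
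for a constant $K'$. Consequently,
$$\limsup_{N\to\infty}a_N\le a_M+\frac{K'}{(\log M)^\gamma}$$
for all large $M$. Letting $M$ tend to infinity along a sequence that realizes the lower limit, we find that $\limsup a_n\le\liminf a_n$. ∎

We conclude with two families for which the exponential bound is automatic. The first one includes all Lie algebras of Cartan type, finite-dimensional or not.

**Corollary 6.4.** *Over an arbitrary field, the PI-exponent exists for:*

- *every Lie algebra of vector fields $\sum_{i=1}^rf_i\partial_i$ with coefficients in a commutative associative algebra equipped with commuting derivations $\partial_1,\ldots,\partial_r$;*
- *every Lie subalgebra of an associative PI-algebra.*

*It also exists for every algebra in the variety generated by any of these.*

*Proof.* Evaluate a multilinear Lie polynomial of degree $n$ on generic vector fields. Each of the $r$ components of the result is a multilinear differential polynomial of total order $n-1$. There are at most $r^n2^{(r+1)n}$ such differential monomials, so $c_n\le r^{n+1}2^{(r+1)n}$.

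In the second case, the codimensions are exponentially bounded by Regev's theorem [12]. Both bounds pass to the varieties generated, so Theorem 6.3 applies. ∎
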